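# Macroscopic components of random real algebraic curves on arbitrary surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the large components of a random real algebraic curve of high degree on a real projective surface. We prove Russo–Seymour–Welsh (RSW) estimates up to the macroscopic scale, for every surface and every positively curved real line bundle. It follows that each isotopy class of simple closed curves permitted by the mod 2 intersection form is realised by a component with probability bounded away from zero. Earlier estimates of this kind required a round sphere or a flat torus. The proof is a perturbation analysis in which curvature is concentrated into point defects, which are then merged one scale at a time.

## 1. Introduction

### 1.1. Random real algebraic curves

Fix a smooth complex projective surface $X$ with an antiholomorphic involution whose fixed locus $M$ is non-empty. Fix also a real holomorphic line bundle $\mathcal L$ with a real Hermitian metric of positive curvature $\Theta$. The Kähler form $\frac i2\Theta$ makes $M$ a closed Riemannian surface, and defines an $L^2(X)$ scalar product on the real holomorphic sections of $\mathcal L^n$. Let $s_n$ be a standard Gaussian vector in this space, and put
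$$Z_n=\{x\in M:s_n(x)=0\}.$$
For large $n$ this is almost surely a smooth curve. Its class $[Z_n]\in H_1(M;\mathbb Z/2)$ is deterministic and depends only on the parity of $n$. The projective plane with its standard metric gives the Kostlan ensemble.

Gayet and Welschinger [GW] proved that the expected number of components of $Z_n$ has order $n$. Their lower bound comes from ovals of diameter $O(n^{-1/2})$. Longer ovals and deep nests of plane curves were recently studied by a related barrier method in [KB]. Local constructions do not decide whether $Z_n$ has, with non-vanishing probability, a component running around a given handle of $M$.

### 1.2. RSW estimates in the presence of symmetry

On the scale $n^{-1/2}$ the section $s_n$ converges to the Bargmann–Fock field, whose covariance is $e^{-|x-y|^2/2}$. Beffara and Gayet [BG], using a method of Tassion [T], showed that the positive set of this field crosses rectangles of a given shape with probability bounded below at all scales. They asked for the corresponding statement for plane algebraic curves, and identified the loss of symmetry as the obstacle.

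Beliaev, Muirhead and Wigman [BMW] answered this question for the Kostlan ensemble. They carried out Tassion's argument on the round sphere, and showed by a perturbation analysis that its positivity hypothesis need only hold approximately. The symmetry hypothesis remained exact, which confines their theory to the sphere and the flat torus. The general theorem of Köhler-Schindler and Tassion [KT] also needs exact symmetry.

A generic $M$ has no isometries, and the case of a general surface has, as far as we know, remained open. The same difficulty is familiar from Voronoi percolation on manifolds [BS]. There the critical parameter can be located by local comparison with the flat model [BDRS], but at criticality the errors of such a comparison accumulate.

### 1.3. Statement of the principal result: large components on any surface

A *quad* $(D;\gamma,\gamma')$ is a piecewise smooth closed disc with two disjoint boundary arcs. A set *crosses* it if it contains a path in $D$ from $\gamma$ to $\gamma'$.

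**Theorem 1.1.** *For every $X$ and $\mathcal L$ as above, the following hold.*

1. *For every quad in $M$, the probability that $Z_n$ crosses it is bounded away from zero as $n\to\infty$.*
2. *Let $\Sigma\subset M$ be a closed one-dimensional submanifold, $\mathcal N$ a tubular neighbourhood of $\Sigma$, and $\varepsilon>0$. There is $c>0$ such that, for all large $n$ with $[Z_n]=[\Sigma]$, the following has probability at least $c$: each component of $\mathcal N$ contains a component of $Z_n$ isotopic to its core, and all components of $Z_n$ not contained in $\mathcal N$ have diameter less than $\varepsilon$.*
3. *For $x\in M$ there is $c>0$ such that, with probability tending to one, at least $c\log n$ nested ovals of $Z_n$ surround $x$.*

A simple closed curve $\gamma$ is a component of some $\Sigma$ with $[\Sigma]=[Z_n]$ exactly when $\gamma\cdot\gamma=\gamma\cdot[Z_n]$ mod 2. So, along each parity of $n$, the probability that $Z_n$ has a component isotopic to $\gamma$ is either zero for this reason, or eventually bounded below. We do not prove that these probabilities converge.

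## 2. Outline of the paper

Theorem 1.1 follows from a result on Gaussian fields on Riemannian surfaces, Theorem 2.2. That result rests in turn on a planar statement, Theorem 2.3.

### 2.1. General RSW estimates for Gaussian fields on a surface

Let $M$ be any closed Riemannian surface and $U\subset M$ an open set. Let $F_R$ be smooth centred Gaussian fields on $U$ with covariances $K_R$, where $R\to\infty$ along a sequence.

**Assumption 2.1.** For all $\varepsilon>0$ and $m\in\mathbb N$, uniformly on compact subsets of $U\times U$:

1. $K_R(x,y)=e^{-R^2\operatorname{dist}(x,y)^2/2}+O(R^{-2+\varepsilon})$;
2. $K_R(x,y)=O(R^{-m})$ if $\operatorname{dist}(x,y)\ge R^{-1+\varepsilon}$;
3. the derivatives of $K_R$ of order $m$ are $O(R^m)$.

By a *circuit* in an annulus we mean a simple closed curve surrounding its hole.

**Theorem 2.2.** *Under Assumption 2.1, for each compact $K\subset U$ there are $c,r_0>0$ with the following properties.*

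1. *Take $m$ annuli $\{r_i\le\operatorname{dist}(x_i,\cdot)\le4r_i\}$ with $x_i\in K$ and $R^{-1}\log^2R\le r_i\le r_0$. Assign signs to them, so that annuli of opposite signs are at least $3R^{-1}\log R$ apart. With probability at least $c^m-o(1)$, each annulus contains a circuit on which $F_R$ has the assigned sign. The error is uniform.*
2. *With probability $1-o(1)$, a given $x\in K$ is surrounded by at least $c\log R$ nested circuits on which $F_R$ has alternating signs.*

### 2.2. RSW estimates for distorted planar fields

Put $\rho=\lceil\log R\rceil$ and $q(t)=\sqrt{2/\pi}\,e^{-t^2}\chi_0(t/\rho)$. Here $\chi_0\ge0$ is smooth, equals $1$ on $[0,\frac12]$ and vanishes on $[1,\infty)$. For a smooth 1-form $\alpha$ on $\mathbb R^2$ write $\|\alpha\|=\sup(|\alpha|+|\nabla\alpha|)$. When $\|\alpha\|\le\frac12$, define
$$e_\alpha(x,y)=\Big(x_1-y_1+\int_{[y,x]}\alpha,\ x_2-y_2\Big),\qquad f_\alpha(x)=\int q(|e_\alpha(x,y)|)\sqrt{1+\alpha_y(\partial_1)}\;W(dy),$$
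where $W$ is white noise. This field is adapted to the metric $(dx_1+\alpha)^2+dx_2^2$.

Write $B_z(r)=z+(-r,r)^2$ and $\mathbb A_z(r,s)=\overline{B_z(s)}\setminus B_z(r)$, omitting $z$ when it is $0$. Let $\mathrm{Circ}_z(r)$ be the event that $\mathbb A_z(r,2r)$ contains a positive circuit. We use the following standard facts; see [MV] for this approach to Gaussian fields.

- **(P1)** The value $f_\alpha(x)$ depends only on $W$ and $\alpha$ within distance $2\rho$ of $x$. Since $q\ge0$, the FKG inequality holds [P], also conditionally on the noise outside any set.
- **(P2)** For $r\ge2\rho$, adding the constant $C\tau$ to the noise on $B_z(r+2\rho)$ raises the field by at least $\tau$ on $B_z(r)$. By the Cameron–Martin formula this changes the law of the noise by at most $C'\tau r$ in total variation.
- **(P3)** On a given square of side $R^2$, $|f_\alpha-f_{\alpha'}|\le\rho^2\|\alpha-\alpha'\|$ outside an event of probability $R^{-100}$. This follows from the Dudley and Borell–TIS inequalities.
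- **(P4)** In the same sense $f_0$ is within $R^{-100}$ of the Bargmann–Fock field. By (P2) and [BG, Theorem 1.1], $\{f_0>0\}$ crosses rectangles of any fixed shape and of size between $1$ and $R^{3/2}$ with probability bounded below.

**Theorem 2.3.** *There are absolute constants $c_0,\eta>0$ such that the following holds for large $R$. Suppose that $|\alpha|\le\eta$ and $|\nabla\alpha|+|\nabla^2\alpha|\le1/R$ everywhere. Then, for $R^{1/2}\le L\le\eta R$,*
$$\mathbb P\big(f_\alpha-R^{-1+\eta}\in\mathrm{Circ}(L)\big)\ge c_0/2.$$

### 2.3. Overview of the proof

We take from [BMW] the idea that a hypothesis of RSW theory may be relaxed once one controls the effect of perturbations on crossing probabilities. Positivity is restored as in that paper, by adding small independent Gaussian fields. To restore symmetry we need a perturbation whose size does not tend to zero with $1/R$. It is controlled in three steps.

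1. Adding an exact form to $\alpha$, in a region where $\alpha$ is closed, is only a change of coordinates. We therefore concentrate $d\alpha$ near the points of a lattice of mesh $\ell$, and merge these *dislocations* to pass from mesh $\ell$ to $2\ell$. At most $C(L/\ell)^{1-\kappa}$ squares of size $\ell$ are pivotal on average, for some $\kappa>0$. So it suffices that one move costs roughly $\ell/R$ times a pivotal probability.
2. A direct coupling gives only a small power of $\ell/R$. However, a dislocation can be moved along any of $k$ disjoint routes with the same result. A $k$-th finite difference of the crossing probability then requires all $k$ routes to be pivotal, and is very small. Polynomial approximation turns this into the required bound on the first difference. This is the main new step.
3. Step 2 needs a four-arm exponent greater than one around a dislocation. We show that the flat field, conditioned on suitable information, is an independent percolation model with the same scaling limits. The gluing theorem of Schramm and Smirnov [SSm] then applies.

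### 2.4. Summary of the remaining sections

Section 3 deduces Theorems 2.2 and 1.1 from Theorem 2.3. Section 4 proves Theorem 2.3, except for the four-arm estimate, which occupies Section 5. Throughout, $R$ is large, and $c,C$ denote positive constants that may change from line to line.

## 3. Proof of Theorem 1.1: large components on any surface

### 3.1. Perturbation of the covariance

With $W$ a white noise on $M$, let
$$g_R(x)=R\int_Mq(R\operatorname{dist}(x,y))\,W(dy).$$
This field satisfies FKG and has range of dependence $2\rho/R$. It also satisfies Assumption 2.1. Indeed, in normal coordinates on a ball of radius $2\rho/R$, distances and areas are Euclidean up to a factor $1+O(\rho^2/R^2)$.

The next lemma is a continuum version of the coupling behind [BMW, Lemma 3.3].

**Lemma 3.1.** *For compact $K\subset U$ and $\varepsilon>0$, one can couple $F_R$ and $g_R$ so that $\sup_K|F_R-g_R|\le R^{-1+\varepsilon}$ with probability $1-o(1)$.*

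*Proof.* Take $\psi\in C_c^\infty(U)$ equal to $1$ on $K$. Let $E$ be the covariance of $\psi F_R$ minus that of $\psi g_R$, and let $\Lambda=(1-R^{-2}\Delta_M)^2$.

Interpolate on balls of radius $1/R$ between the uniform bounds and the derivative bounds of Assumption 2.1. This shows, for all $\varepsilon'>0$ and $m$, that the kernel of $\Lambda E\Lambda$ is $O(R^{-2+\varepsilon'})$ everywhere and $O(R^{-m})$ at distances above $R^{-1+\varepsilon'}$. By Schur's test its operator norm is at most $\sigma^2:=R^{-4+\varepsilon}$. Hence $\pm E\le\sigma^2\Lambda^{-2}$.

Let $Y,Y'$ be independent Gaussian fields with covariances $\sigma^2\Lambda^{-2}$ and $\sigma^2\Lambda^{-2}+E$. Then $\psi F_R+Y$ and $\psi g_R+Y'$ have the same law, and we couple them to be equal. The Sobolev bound $|u|+R^{-1}|\nabla u|\le CR\|\Lambda u\|_2$ shows that $Y$, $Y'$, $R^{-1}\nabla Y$ and $R^{-1}\nabla Y'$ have variance at most $CR^{-2+\varepsilon}$. So $\sup(|Y|+|Y'|)\le R^{-1+\varepsilon}$ with probability $1-o(1)$. ∎

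### 3.2. Proof of Theorem 2.2 assuming Theorem 2.3

Near $x\in M$ choose semi-geodesic coordinates, in which the metric is $a(y)^2dy_1^2+dy_2^2$ with $a=1+O(|y|^2)$. Dilate by $R$, and let $\alpha$ be $(a(y/R)-1)dy_1$, cut off smoothly at a small multiple of $R$. This form satisfies the hypotheses of Theorem 2.3, uniformly in $x$. Inside the cut-off region the kernels defining $g_R$ and $f_\alpha$ differ by $O(\rho^C/R)$ in $C^1$. So the fields differ by at most $\rho^{C'}/R$ with probability $1-o(1)$.

Put $L=1.1Rr$. For $r\le r_0$ the annulus $\mathbb A(L,2L)$ lies inside $\{r\le\operatorname{dist}(x,\cdot)\le4r\}$. We claim that
$$\mathbb P\big(g_R>\tfrac12R^{-1+\eta}\text{ on a circuit in this annulus}\big)\ge c. \tag{3.1}$$
For $L\ge R^{1/2}$ this follows from Theorem 2.3. For smaller $L$, the form $\alpha$ has norm $O(1/R)$ on $B(3L)$, and (P2)–(P4) give the claim, as we may take $\eta<1/4$.

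The same bound holds for $-g_R$. Events of equal sign are positively correlated, and the two families of opposite signs are independent. Lemma 3.1 with $\varepsilon=\eta/2$ now gives part 1.

For part 2 take the radii $10^jR^{-1/2}\le r_0$ with alternating signs. The events (3.1) are then independent, so the law of large numbers applies to consecutive pairs of them. Lemma 3.1 transfers the conclusion to $F_R$. ∎

### 3.3. Concluding the proof of Theorem 1.1

The covariance of $s_n$ is the restriction to $M$ of the Bergman kernel $\mathcal B_n$ of $\mathcal L^n$. We use the following estimates:

- $\pi^2n^{-2}|\mathcal B_n(x,y)|=e^{-n\operatorname{dist}(x,y)^2/2}+O(1/n)$;
- $\mathcal B_n=O(n^{-m})$ for every $m$ at distances above $n^{-1/2+\varepsilon}$;
- the covariant derivatives of $\mathcal B_n$ of order $m$ are $O(n^{2+m/2})$.

They are contained in the off-diagonal expansion of [DLM] and [MM, Chapter 4], whose term of order $n^{-1/2}$ vanishes (see also [LS]).

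The surface $M$ is totally geodesic in $X$, and real sections of unit length are parallel along it. Suppose that $\mathcal L^n$ has such a section $\sigma$ over $U\subset M$. Then $F_R=\pi s_n/(n\sigma)$ satisfies Assumption 2.1 with $R=\sqrt n$. The sign of its covariance near the diagonal is fixed by continuity.

*Part 1.* Let $U$ be a disc containing the quad. Choose two disjoint arcs that cross the quad and protrude slightly through $\gamma$ and $\gamma'$. Cover them by finitely many discs of small fixed radius. With probability bounded below, the discs along the first arc are surrounded by positive circuits and those along the second by negative circuits. The outermost circuits along each arc form a connected set that crosses the quad. Between a positive and a negative crossing there is a crossing by $Z_n$.

*Part 2.* Since $[\Sigma]=[Z_n]$, some smooth real section $\sigma_0$ of $\mathcal L^n|_M$ vanishes transversally exactly on $\Sigma$. Take $U=M\setminus\Sigma$ and $\sigma=\sigma_0/|\sigma_0|$. Let $\mathcal N'\Subset\mathcal N$ be a thinner open tubular neighbourhood, and cover $M\setminus\mathcal N'$ by finitely many small discs. With probability bounded below all of them are surrounded by positive circuits. Every component of $Z_n$ meeting $M\setminus\mathcal N'$ then has diameter less than $\varepsilon$.

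Fix corresponding components $\Sigma_i\subset\mathcal N_i'\subset\mathcal N_i$. Let $V\subset\mathcal N_i$ be the union of $\mathcal N_i'$ with the closed discs bounded by the circuits along $\partial\mathcal N_i'$. The linear homotopy from $\sigma_0$ to $s_n$ has no zero on $\partial V$. So $Z_n\cap V$ is homologous to $\Sigma_i$ mod 2 in $\mathcal N_i$. One of its components is therefore non-zero mod 2. In an annulus or a Möbius band such a curve is isotopic to the core.

*Part 3* follows from part 2 of Theorem 2.2. ∎

## 4. Proof of Theorem 2.3: RSW estimates for distorted planar fields

### 4.1. Changes of coordinates and pivotal squares

If $\alpha=dv$ on the $4\rho$-neighbourhood of a rectangle, a change of variables shows that on this rectangle
$$f_\alpha(x)\overset{\rm law}=f_0(x_1+v(x),x_2). \tag{4.1}$$
We also need a version for multiply connected regions.

**Lemma 4.1.** *Let $v\in C_c^\infty$, with $\|\alpha\|,\|\alpha+dv\|\le\frac12$, and let $\alpha$ be closed within distance $4\rho$ of $\operatorname{supp}v$. Then $f_{\alpha+dv}\circ\phi$ has the law of $f_\alpha$, for a diffeomorphism $\phi$ that is the identity off $\operatorname{supp}v$ and moves points by at most $2\sup|v|$.*

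*Proof.* Let $\alpha_s=\alpha+s\,dv$, and let $\phi_s$ be the flow of $-v(1+\alpha_s(\partial_1))^{-1}\partial_1$. We claim that $e_{\alpha_s}(\phi_sx,\phi_sy)$ has zero derivative in $s$ whenever the two points are within $3\rho$ of each other. If both lie outside $\operatorname{supp}v$, this is clear. Otherwise $\alpha_s$ is closed near the segment joining them, and the motion of each endpoint cancels the term $v$ there.

Hence $q(|e_{\alpha_s}(\phi_sx,\phi_sy)|)$ is constant in $s$ for all $x,y$. Letting $y\to x$ in the claim shows that $\phi_s$ also matches the area forms $(1+\alpha_s(\partial_1))\,dx$. Take $\phi=\phi_1$. ∎

We regard percolation events as functions of the set $\mathcal S=\{f>0\}$. A square $B$ is *pivotal* for an increasing event $A$ if $\mathcal S\cup B\in A$ and $\mathcal S\setminus B\notin A$. This depends only on the field outside $B$.

Given a bounded function $H$ and a square $B_z(r)$, put $H_z^+=H(\mathcal S\cup B_z(r))$ and $H_z^-=H(\mathcal S\setminus B_z(r))$. We say that $H$ is *regular* at this square if:

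- $H$ is increasing in the configuration on $B_z(4r)$;
- $H=H_z^+$ when $\mathbb A_z(r,2r)$ contains a positive circuit, and $H=H_z^-$ when it contains a negative one.

For example, the event that an annulus contains a positive circuit is regular whenever $B_z(4r)$ lies in that annulus.

Let $r\ge100\rho$, and set
$$Y_z=\frac{\mathbf 1\{f\in\mathrm{Circ}_z(r)\}-\mathbf 1\{-f\in\mathrm{Circ}_z(r)\}}{\mathbb P(\mathrm{Circ}_z(r))}.$$
This variable is centred and depends only on the noise in $B_z(3r)$. For regular $H$, the FKG inequality gives
$$\mathbb E[HY_z]\ge\mathbb E[H_z^+-H_z^-], \tag{4.2}$$
also conditionally on the noise outside any set containing $B_z(3r)$. Testing against circuit variables is an idea of Garban [SSm, Appendix B].

Call $H$ *macroscopic at scale $L$* if $|H|\le1$ and $H$ is determined by the components of $\mathcal S\cap B(CL)$ of diameter at least $L/C$.

**Lemma 4.2.** *Let $100\rho\le r\le L$, and suppose that $\mathbb P(f_\alpha\in\mathrm{Circ}_z(s))\ge c_0$ for all $z$ and all $s\in[r,L/2]$. There is $\kappa=\kappa(c_0)\in(0,\frac14)$ such that the following hold for $H$ macroscopic at scale $L$.*

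1. *Split the noise along a square grid of mesh at most $10r$. Let $H=\sum_IH_I$ be the Efron–Stein decomposition, indexed by sets of cells. Then $\sum_{|I|=j}\|H_I\|_2^2\le Cj(r/L)^{2\kappa}$ for $j\ge1$.*
2. *If $H$ is regular at $B_z(r)$ for all $z$ in an $(r/100)$-separated subset of $B(CL)$, then $\sum_z\mathbb E[H_z^+-H_z^-]\le C(L/r)^{1-\kappa}$.*
3. *If $H=\mathbf 1_A$ with $A$ increasing, then $\mathbb P(f_\alpha-\tau\in A)\ge\mathbb P(f_\alpha\in A)-C\tau L(r/L)^\kappa$.*

*Proof.* Negative circuits in well-separated annuli are independent, so one-arm probabilities decay polynomially between the scales $r$ and $L$. Take a uniformly translated grid of lines of mesh $L/2C$. Explore the positive components meeting it, revealing the noise within distance $3\rho$ of the grid and of the explored set. This determines $H$. A cell at distance $s$ from the grid is revealed with probability at most $C(r/s)^{2\kappa}$. So each cell is revealed with probability at most $\delta=C(r/L)^{2\kappa}$.

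Part 1 is the inequality of Schramm and Steif [SSt], whose proof works on any product space. We recall it. Let $H_j=\sum_{|I|=j}H_I$, let $\mathcal T$ be the information revealed, and let $\mathcal J$ be the set of revealed cells. Given $\mathcal T$, the terms $H_I$ with $I\cap\mathcal J=\varnothing$ are the terms of top degree in $H_j$. Therefore
$$\|H_j\|_2^4=\mathbb E\big[H\,\mathbb E[H_j|\mathcal T]\big]^2\le\|\mathbb E[H_j|\mathcal T]\|_2^2\le\sum_{|I|=j}\mathbb P(I\cap\mathcal J\ne\varnothing)\|H_I\|_2^2\le j\delta\|H_j\|_2^2 .$$

For part 2, split the points into boundedly many classes, such that within a class the squares $B_z(3r)$ lie in distinct cells of a grid of mesh $10r$. Part 1 gives $\sum_z\mathbb E[HY_z]^2\le C\delta$. Now use (4.2) and the Cauchy–Schwarz inequality.

Part 3 follows Dewan and Muirhead [DM]. The relative entropy of the law of the exploration under $W$, with respect to its law under $W-C\tau$, is at most $C\tau^2$ times the expected revealed area. This is at most $C\tau^2L^2\delta$. Pinsker's inequality concludes the proof. ∎

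Let $\mathrm{Four}_z(r,s)$ be the event that two distinct components of $\mathcal S\cap\mathbb A_z(r,s)$ join the two boundaries of the annulus. It implies the same event in any concentric sub-annulus. Suppose that $B_z(r)$ is pivotal for the existence of a positive circuit in an annulus containing $\overline{B_z(s)}$. Then $\mathrm{Four}_z(r,s)$ holds, since otherwise the circuit could be rerouted.

**Proposition 4.3.** *There is an absolute constant $\kappa'>0$ such that for each $\theta>0$ there are $\eta_0,C>0$ with the following property. Let $\|\alpha\|\le\eta_0$ and $R^\theta\le r\le s\le R$. If $\alpha$ is closed on $\mathbb A_z(r,s)$, except possibly on one square $B_{z'}(r)$, then*
$$\mathbb P(f_\alpha\in\mathrm{Four}_z(r,s))\le C(r/s)^{1+\kappa'}.$$

The proof is given in Section 5.

### 4.2. Moving one dislocation

Let $\vartheta_w(x)=w^{-2}\vartheta(x/w)$, where $\vartheta$ is a smooth radial probability density supported in the open unit disc. For a broken line $\Gamma$ from $p$ to $p'$, set
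$$J^w_\Gamma(x)=\Big(\int_\Gamma\vartheta_w(x-y)\,dy_2\Big)dx_1-\Big(\int_\Gamma\vartheta_w(x-y)\,dy_1\Big)dx_2 .$$
Identifying 2-forms with functions, we have $dJ^w_\Gamma=\vartheta_w(\cdot-p')-\vartheta_w(\cdot-p)$. Also $\|J_\Gamma^w\|\le C/w$ if $w\ge1$ and $\Gamma$ has at most two segments.

Fix $\theta\in(0,1/100)$, and take $\eta_0\le10^{-8}$ from Proposition 4.3. For a scale $\ell$ put
$$\lambda=(R/\ell)^\theta,\qquad t_0=\ell^2/R,\qquad w=w_\ell=\max(R^\theta,\lambda t_0).$$
Let $\mathbb A$ be a square annulus, $A$ the event that it contains a positive circuit, and $P(\beta)=\mathbb P(f_\beta\in A)$.

**Proposition 4.4.** *For each $C_0\ge1$ there is $C$ such that the following holds if $\eta$ is small enough and $R^{3\theta}\le\ell\le\eta R$. Let $\|\beta\|\le\eta_0/2$, with $\beta$ closed outside the squares $B_z(w)$, $z\in\ell\mathbb Z^2$. Let $p,p'\in\ell\mathbb Z^2$ satisfy $|p-p'|_\infty\le\ell$ and $B:=B_p(100\ell)\subset\mathbb A$. Let*
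$$\omega=bJ^w_{[p,p']}+\omega',\qquad|b|\le C_0t_0,\qquad\operatorname{supp}\omega'\subset B_p(w),\qquad\|\omega'\|\le C_0t_0/w.$$
*If $\Pi$ denotes the probability that $B$ is pivotal for $A$ under $f_\beta$, then*
$$|P(\beta+\omega)-P(\beta)|\le C(\ell/R)^{1-10\theta}\,\Pi+R^{-10}.$$

*Proof.* Fix an integer $k\ge4+1/(\kappa'\theta)$, and then a large constant $C_1$. Put $t_1=\ell/(100C_1\lambda)$ and $w(t)=\max(w,C_1t)$. Given $t\in[t_0,t_1]$, let $u=\lambda w(t)$. Then $u\le\ell/100$. All forms below agree with $\beta$ outside $B_p(3\ell)$. They have norm at most $\eta_0$ if $C_1$ is large and $\eta$ is small.

*Step 1: changes near the endpoints.* Suppose that $\beta'$ and $\beta''$ agree outside $B_p(4u)$, are closed on $\mathbb A_p(4u,\ell/2)$, and satisfy $\|\beta'-\beta''\|\le Ct$. We claim that
$$|P(\beta')-P(\beta'')|\le C\Pi\lambda^9t/\ell+R^{-50}. \tag{4.3}$$

If $B_p(7u)$ is pivotal, then $B$ is pivotal and $\mathrm{Four}_p(7u,\ell/4)$ holds. These two events are independent. By Proposition 4.3, $B_p(7u)$ is therefore pivotal with probability at most $C\Pi u/\ell$. If $\lambda t\ge R^\theta$, then $u\le C\lambda^2t$, and (4.3) follows.

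Otherwise $\ell^2/R\le R^\theta$, so $R^\theta\le\lambda^3$ and $u\le C\lambda^4$. By (P2) and (P3), outside an event of probability $R^{-100}$, the field $f_{\beta''}$ lies between the two fields obtained from $f_{\beta'}$ by adding $\pm C\rho^2t$ to the noise on $B_p(6u)$. Condition on the noise outside that square. The conditional probabilities of $A$ for these two fields differ by at most $C\rho^2tu$, and they are equal unless $B_p(7u)$ is pivotal. Since $\rho^2u^2\le C\lambda^9$, we again obtain (4.3).

The same estimate holds at $p'$. Taking $t=t_0$ disposes of $\omega'$, which we absorb into $\beta$. So we may assume that $\omega'=0$ and $p\ne p'$. Reversing the segment if necessary, we may also assume that $b\ge0$. Define
$$G(x)=P\big(\beta+xJ^{w(x)}_{[p,p']}\big),\qquad0\le x\le t_1.$$
Since $w(b)=w$, our task is to bound $G(b)-G(0)$.

*Step 2: several routes.* Let $\mathbf n$ be a unit normal to $[p,p']$. For $1\le i\le k$, let $\Gamma_i$ be the broken line with vertices
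$$p+\frac{iu}{k}\mathbf n,\qquad\frac{p+p'}2+\frac{i\ell}{10k}\mathbf n,\qquad p'+\frac{iu}k\mathbf n.$$
A point of $\Gamma_i$ at distance $D$ from its nearer end is at distance at least $c(u+D)$ from the other $\Gamma_j$, from $[p,p']$, and from $\ell\mathbb Z^2$.

Let $x,s\ge0$ satisfy $x+ks\le t$. For $I\subset\{1,\dots,k\}$ put
$$\beta_I=\beta+xJ^{w(t)}_{[p,p']}+s\sum_{i\in I}J^{w(t)}_{\Gamma_i}.$$
Consider the difference between $\beta_I$ and the form defining $G(x+|I|s)$. Outside $B_p(2u)\cup B_{p'}(2u)$ it is closed, and it has zero integral around each of these squares. So it equals $dv$ there. The function $v$ vanishes at distance more than $\ell/5$ from $[p,p']$, and $|v|\le Ct$.

Let $\chi$ be a cut-off that vanishes on the squares of radius $3u$ around $p,p'$ and equals $1$ outside those of radius $4u$. By Lemma 4.1, adding $d(\chi v)$ does not change $P$. What remains of the difference is covered by Step 1, applied at $p$ and then at $p'$. Hence
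$$|P(\beta_I)-G(x+|I|s)|\le C\Pi\lambda^9t/\ell+2R^{-50}. \tag{4.4}$$

*Step 3: the $k$-th difference.* Realise all the fields with the same noise, and suppose that
$$\sum_I(-1)^{|I|}\mathbf 1\{f_{\beta_I}\in A\}\ne0.$$
Then $B$ is pivotal. Moreover, for each $i$ there is $I\not\ni i$ such that adding $\Gamma_i$ to $\beta_I$ changes the outcome.

Add $\Gamma_i$ in consecutive pieces of length about $w(t)$, with endpoints $z_m$. Some piece changes the outcome, so some square $B_{z_m}(3w(t))$ is pivotal for the field with $\Gamma_i$ truncated at $z_m$. This field then satisfies
$$\mathrm{Four}_{z_m}\big(3w(t),\,c'(u+D_m)\big),$$
where $D_m$ is the distance from $z_m$ to the nearer end of $\Gamma_i$. Let $E_i$ be the union of these events over $m$.

For small $c'$ the annuli stay away from the other routes. So $E_i$ does not depend on $I$, and the events $E_1,\dots,E_k$ and $\{B\text{ is pivotal}\}$ are independent. In each annulus the form is closed except near the starting point of $\Gamma_i$. Proposition 4.3 gives
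$$\mathbb P(E_i)\le C\sum_{m\ge0}(\lambda+m)^{-1-\kappa'}\le C\lambda^{-\kappa'}.$$
We have $\lambda^{-k\kappa'}\le\ell/R\le t/\ell$. Together with (4.4), this shows that the $k$-th difference of $G$ with step $s$ satisfies
$$|\Delta_s^kG(x)|\le\mu t\quad\text{if }x+ks\le t,\qquad\mu:=C(\Pi\lambda^9/\ell+R^{-40}).$$

*Step 4: the first difference.* Whitney's theorem [W] states that a bounded function on an interval whose $k$-th differences are at most $\delta$ lies within $C_k\delta$ of a polynomial of degree less than $k$. So for each $t\in[t_0,t_1]$ there is such a polynomial $Q_t$ with $|G-Q_t|\le C\mu t$ on $[0,t]$.

By Markov's inequality for polynomials, $|Q_t'-Q_{2t}'|\le C\mu$ on $[0,t]$. The oscillation of $G$ is at most $\Pi\le\mu t_1$, so also $|Q_{t_1}'|\le C\mu$. Sum over $t=2^{-j}t_1$ down to a value in $[C_0t_0,2C_0t_0]$. We obtain
$$|G(b)-G(0)|\le C\mu t_0\log(R/\ell)\le C\Pi\lambda^{10}\ell/R+R^{-10}.\qquad∎$$

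### 4.3. Concluding the proof of Theorem 2.3

We first fix $c_0$. Suppose that $\|\beta\|\le10^{-8}$, that $\beta$ is closed outside the squares $B_p(\ell/100)$, $p\in\ell\mathbb Z^2$, and that $\rho^2\le\ell\le R$. For $100\ell\le L\le10^5\ell$, the annulus $\mathbb A_z(1.1L,1.9L)$ contains a ring of four rectangles of width $\ell/2$ running between rows and columns of the lattice. By (4.1), (P4) and FKG,
$$\mathbb P\big(f_\beta\text{ has a positive circuit in }\mathbb A_z(1.1L,1.9L)\big)\ge2c_0 \tag{4.5}$$
for an absolute $c_0>0$. Take $\kappa=\kappa(c_0)$ from Lemma 4.2, and set $\theta=\kappa/100$ and $\ell_0=R^{3\theta}$. The constant $\eta\le\theta$ is chosen last.

*The forms.* Let $(\psi_p)_{p\in\ell_0\mathbb Z^2}$ be a smooth periodic partition of unity at scale $\ell_0$, and put $b_{p,\ell_0}=\int\psi_p\,d\alpha$. The 2-form $b_{p,\ell_0}\vartheta_{w_{\ell_0/2}}(\cdot-p)-\psi_p\,d\alpha$ has integral zero. It therefore has a primitive supported in $B_p(C\ell_0)$, of norm at most $C\ell_0^3/R$. Adding these primitives to $\alpha$ gives a form $\alpha_{\ell_0}$ with $\|\alpha_{\ell_0}-\alpha\|\le CR^{-1+9\theta}$. For $\ell=\ell_0$ it satisfies
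$$d\alpha_\ell=\sum_{p\in\ell\mathbb Z^2}b_{p,\ell}\,\vartheta_{w_{\ell/2}}(\cdot-p),\qquad|b_{p,\ell}|\le C\ell^2/R. \tag{4.6}$$

Given $\alpha_\ell$ and $p\in\ell\mathbb Z^2$, round the coordinates of $p$ down to get $p'\in2\ell\mathbb Z^2$. Let $\omega_p'$ be the rotation-invariant angular primitive of $b_{p,\ell}(\vartheta_{w_\ell}-\vartheta_{w_{\ell/2}})(\cdot-p)$. Put
$$\omega_p=b_{p,\ell}J^{w_\ell}_{[p,p']}+\omega_p',\qquad\alpha_{2\ell}=\alpha_\ell+\sum_p\omega_p .$$
Each $p'$ receives four contributions, so (4.6) persists with the same constant.

A *form of level $\ell$* is any form $\alpha_\ell+\sum_{p\in\mathcal P}\omega_p$ with $\mathcal P\subset\ell\mathbb Z^2$. We have $\|\omega_p\|\le C(\ell/R)^\theta$, and the supports have bounded overlap. So all forms of level at most $\eta R$ have norm at most $C\eta^\theta\le\eta_0/2$. Proposition 4.4 therefore applies to the addition of each $\omega_p$.

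*Claim.* For every level $\ell$, every form $\beta$ of that level, every $z$ and every $L\in[100\ell,\eta R]$, we have $\mathbb P(f_\beta\in\mathrm{Circ}_z(L))\ge c_0$.

We use induction on the scale, assuming the claim at scales up to $L/2$ for all levels. If $L\le10^5\ell$, it follows from (4.5). Otherwise let $\ell^*$ be the first level with $L\le10^5\ell^*$. For levels $\ell\le\ell'\le\ell^*$ put
$$\mathbb A^{\ell'}=\mathbb A_z\big(L+10^3(\ell'-\ell),\ 2L-10^3(\ell'-\ell)\big)\supset\mathbb A_z(1.1L,1.9L).$$

Start from a form of level $\ell'<\ell^*$. Add each missing $\omega_p$ with $B_p(400\ell')\subset\mathbb A^{\ell'}$, at independent uniform times in $[0,1]$. Consider the averaged probability of a positive circuit in $\mathbb A^{\ell'}$. Its time derivative is the sum over $p$ of the expected effect of adding $\omega_p$.

The probability that $B_p(100\ell')$ is pivotal does not depend on whether $\omega_p$ is present. At each time the form has level $\ell'$, so the induction hypothesis allows us to apply part 2 of Lemma 4.2 with $r=100\ell'$. By Proposition 4.4, the probability changes in total by at most
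$$C(\ell'/R)^{1-10\theta}(L/\ell')^{1-\kappa}+R^{-7}.$$
The final form agrees with $\alpha_{2\ell'}$ within distance $2\rho$ of $\mathbb A^{2\ell'}$, and a circuit in $\mathbb A^{2\ell'}$ is also a circuit in $\mathbb A^{\ell'}$. We can therefore repeat the argument at the next level.

At level $\ell^*$ we use (4.5). Since $10\theta<\kappa$, the errors form a geometric series, and
$$\mathbb P(f_\beta\in\mathrm{Circ}_z(L))\ge2c_0-C(L/R)^{1-10\theta}-R^{-6}.$$
The constant $C$ is independent of $L$ and $\eta$. For small $\eta$ this proves the claim.

Finally let $\tau=R^{-1+10\theta}$. By (P3), $f_\alpha-R^{-1+\eta}\ge f_{\alpha_{\ell_0}}-\tau$ on $\mathbb A(L,2L)$ with probability $1-o(1)$. The claim and part 3 of Lemma 4.2 give
$$\mathbb P\big(f_{\alpha_{\ell_0}}-\tau\in\mathrm{Circ}(L)\big)\ge c_0-CR^{13\theta-\kappa}=c_0-o(1).$$
This proves Theorem 2.3. ∎

## 5. The four-arm estimate

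It remains to prove Proposition 4.3. In this section $R\to\infty$ along a sequence, $R^\theta\le r\le R$, and $\kappa$ is the exponent of Lemma 4.2 for the flat field $f_0$. We colour $\mathcal S=r^{-1}\{f_0>0\}$ black and its complement white.

### 5.1. An independent percolation model inside the flat field

A *tile model* is a locally finite trivalent tiling whose tiles are coloured black independently, with arbitrary probabilities in $[0,1]$. A *connection event* asks for a black path from $T$ to $T'$ in $\Omega$. Here $\Omega$ is a fixed compact polygonal surface with boundary, and $T,T'\subset\Omega$ are fixed disjoint, closed, connected polygonal sets with more than one point.

**Proposition 5.1.** *There are a $\sigma$-field $\mathcal G$ and a colouring $\mathcal S^\sharp$ such that:*

*(a) given $\mathcal G$, the colouring $\mathcal S^\sharp$ is a tile model with tiles of diameter $o(1)$;*

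*(b) each monochromatic path of diameter at least $\rho^2/r$ in one of $\mathcal S,\mathcal S^\sharp$ is within Fréchet distance $\rho^2/r$ of a path of the same colour in the other;*

*(c) if $A$ is a finite Boolean combination of connection events, then $\mathbb P(\mathcal S\in A\mid\mathcal G)-\mathbb P(\mathcal S\in A)\to0$ in probability.*

The proof combines noise sensitivity, established for the Bargmann–Fock field in [GV], with an Efron–Stein argument in the spirit of [AGMT].

*Proof.* We work in unscaled coordinates.

*Step 1: coins.* Choose $\varepsilon\asymp r^{-\kappa/10}$ with $\pi/2\varepsilon\in\mathbb N$. For a small absolute $\zeta>0$, put $\xi=\varepsilon^{\zeta/2}$ and $\nu=\varepsilon^{5\zeta}$. Fix a constant integer $k$ with $\xi^k\le r^{-3}$, and let $s_j=10^{j+2}\rho$.

Independently give each $z\in\mathbb Z^2$ the mark $j\in\{1,\dots,k\}$ with probability $\xi^j$, and otherwise no mark. A marked site is *active* if no other marked site lies within distance $\rho^2$. If its mark is $j$, its *block* is $B_z(s_j)$.

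Let $W'=W\cos\varepsilon+\widetilde W\sin\varepsilon$, with $\widetilde W$ an independent white noise. On each block a fair coin selects $W$ or $W'$, and elsewhere we use $W$. The result is a white noise independent of the marks, and we build $\mathcal S$ from it. Let $\mathcal G_0$ be generated by the marks, $W$ and $\widetilde W$.

*Step 2: bad sites.* Near an active site $z$ with mark $j$, let $g$ be the field when $W$ is selected and $g+h$ the field when $W'$ is selected. The support of $h$ lies in $B_z(2s_j)$. Put
$$\mathcal U=\{x\in B_z(2s_j):|g(x)|\le\varepsilon\rho,\ |\nabla g(x)|\le\sqrt\varepsilon\}.$$
Call $z$ *good* if the following hold, and *bad* otherwise:

- $\|g\|_{C^3}\le\rho$ and $\|h\|_{C^3}\le\varepsilon\rho$ on $B_z(3s_j)$;
- $\operatorname{diam}\mathcal U\le\nu^4$, and $|\partial_1^2g|\ge\nu$ on $\mathcal U$.

The first condition fails with probability at most $R^{-100}$. For the second we use a volume argument as in [NS]. Under the first condition, a point of $\mathcal U$ is the centre of a disc of radius $\sqrt\varepsilon$ on which $|g|\le C\varepsilon\rho$ and $|\nabla g|\le C\rho\sqrt\varepsilon$. The expected area where these inequalities hold is at most $\rho^C\varepsilon^2$. So $\mathbb P(\mathcal U\ne\varnothing)\le\rho^C\varepsilon$. Requiring also $|\partial_1^2g|\le\nu$ at the point gains a factor $\nu$, because $(g,\nabla g,\partial_1^2g)$ is non-degenerate.

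For the Bargmann–Fock field, consider the covariance determinant of the values and gradients at two points at distance $t$. It is analytic in $t$, positive for $t>0$, and tends to $1$ at infinity. It is therefore at least $c\min(1,t)^C$. The same bound holds for $g$ when $t\ge\nu^4/2$. The volume argument applied to pairs of points now gives $\mathbb P(\operatorname{diam}\mathcal U>\nu^4)\le\rho^C\varepsilon^2\nu^{-C}$. For small $\zeta$ we conclude that
$$\mathbb P(z\text{ is bad})\le\varepsilon^{1+4\zeta}. \tag{5.1}$$
Let $\mathcal G$ be generated by $\mathcal G_0$ and the coins of the bad sites.

*Step 3: tiles.* We use the isotopy lemma: a smooth family of functions with no singular zero in the region where it varies has isotopic sign patterns, by an isotopy supported near that region.

If $z$ is good and $\mathcal U=\varnothing$, the lemma applies to $g+sh$, $0\le s\le1$. If $z$ is good and $x\in\mathcal U$, let
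$$D=x+[-\nu^2,\nu^2]\times[-3\nu^4,3\nu^4].$$
On the vertical sides of $D$ we have $g=\frac12\nu^4\partial_1^2g(x)+o(\nu^5)$, which has constant sign. On the horizontal sides $g$ is strictly convex or strictly concave. So $g$ has at most four zeros on $\partial D$. After a tiny adjustment of $D$ we may take them to be simple.

Let $\chi$ be a cut-off supported inside $D$ and equal to $1$ near $\mathcal U$, with $|\nabla\chi|\le C\nu^{-4}$. The family $g+\chi h+s(1-\chi)h$ is constant near $\mathcal U$, and has no singular zero in $B_z(2s_j)\setminus\mathcal U$. Thus $g+h$ is isotopic to $g+\chi h$, which equals $g$ outside $D$.

Since $\partial D$ has at most four sign changes, the only relevant feature of the interior of $D$ is whether it joins two distinct positive arcs of $\partial D$. Colour all of $D$ black if the selected field, $g$ or $g+\chi h$, does so, and white otherwise. Outside these rectangles use the sign of the field built from $W$ at good sites and from the selected noise at bad sites. That part is $\mathcal G$-measurable, and we cut it into small tiles of deterministic colour. After scaling by $1/r$ we obtain $\mathcal S^\sharp$, with properties (a) and (b).

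*Step 4: conditioning on $\mathcal G_0$.* By inclusion–exclusion it suffices to prove (c) when $A$ is an intersection of connection events. Then $H=\mathbf 1_A$ is increasing and macroscopic at scale $r$. Decompose it along unit cells.

Sample the coins twice. On each block the two resulting noises are equal with probability $\frac12$, and otherwise have correlation $\cos\varepsilon$. If $N_I$ is the number of blocks meeting $I$, it follows that
$$\operatorname{Var}\mathbb P(A\mid\mathcal G_0)\le\sum_{I\ne\varnothing}\|H_I\|_2^2\;\mathbb E\Big(\frac{1+\cos\varepsilon}2\Big)^{N_I}.$$
By Lemma 4.2, the sets with $|I|\le\varepsilon^{-3}$ contribute at most $C\varepsilon^{-6}(\rho/r)^{2\kappa}\to0$. For a larger set, $N_I$ dominates a binomial variable with $\lfloor\varepsilon^{-3}\rho^{-5}\rfloor$ trials and success probability $\xi/2$. So the expectation tends to zero uniformly, and $\operatorname{Var}\mathbb P(A\mid\mathcal G_0)\to0$.

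*Step 5: revealing the bad coins.* The function $H$ is regular at every square of size at most $\rho^2$. Indeed, a long positive path cannot enter a small negative circuit, and it can be rerouted along a positive one. Near $\partial\Omega$ one reroutes along the arcs of the circuit that cut off small pieces of $\Omega$. A target meeting such a piece also meets its arc.

Fix $z$ and condition on its being active. Let $\mathcal H$ be generated by $W$, by $\widetilde W$ outside $B_z(s_{k+1})$, by the other marks, and by the other bad coins. Let $\mathcal H_j$ be the same with $W|_{B_z(s_j)}$ omitted. Selecting $W$ at $z$, define
$$\Phi=\mathbb P(A\mid\mathcal H),\qquad\pi_j=\mathbb P\big(B_z(2s_j)\text{ is pivotal}\mid\mathcal H\big),\quad0\le j\le k+1.$$
Then $\pi_j$ is $\mathcal H_j$-measurable and increasing in $j$. For $1\le j\le k$, let $\Delta_j$ be the change in $\Phi$ when $W$ is replaced by $W'$ on $B_z(s_j)$. We have $|\Delta_j|\le\pi_j$. Put
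$$a_j=\sum_z\mathbb E\pi_j^2,\qquad b_j=\sum_z\mathbb E\big[\Delta_j^2;\ z\text{ is good for the mark }j\big].$$
Given $\mathcal G$, the variables $\Delta/2$ at good sites are the first-level Fourier coefficients of $H$ in the coins. Bessel's inequality gives $b_j\le2\xi^{-j}$.

Rotating the noise on $B_z(s_j)$ by the angle $\varepsilon$, $\pi/2\varepsilon$ times in succession, produces an independent copy. Hence, by the triangle inequality and (4.2) at the square $B_z(2s_{j-1})$,
$$\mathbb E\big[|\Delta_j|\,\big|\,\mathcal H_j\big]\ge c\varepsilon\,\mathbb E\big[|\Phi-\mathbb E[\Phi|\mathcal H_j]|\,\big|\,\mathcal H_j\big]\ge c'\varepsilon\,\mathbb E[\pi_{j-1}\mid\mathcal H_j]. \tag{5.2}$$

At a good site $\Delta_j$ vanishes unless one of the following occurs in $B_z(2s_j)$:

- $\mathcal U\ne\varnothing$;
- $|g|\le\varepsilon\rho$ at a vertex of the polygons defining $A$;
- at some point of one of their sides, $|g|\le\varepsilon\rho$ and the tangential derivative of $g$ is at most $\sqrt\varepsilon$ in absolute value.

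This is the isotopy lemma again, with an isotopy preserving the polygons. By the volume argument these events have total probability at most $\rho^C\varepsilon$. Like the event that $z$ is bad, they are independent of $\mathcal H_{j+1}$.

Multiply (5.2) by $\pi_{j+1}$, take expectations, and sum over $z$. With (5.1) and the Cauchy–Schwarz inequality we get
$$c\varepsilon a_{j-1}\le\sqrt{b_j\,\rho^C\varepsilon\,a_{j+1}}+\varepsilon^{1+4\zeta}a_{j+1},$$
and so
$$a_{j-1}\le\rho^C\varepsilon^{-1-2\zeta}\xi^{-j}+C\varepsilon^{2\zeta}a_{j+1}\qquad(1\le j\le k).$$
Let $a^*=\max_j\xi^ja_j$. For $j\ge k$ we have $\xi^ja_j\le1$, because $a_j\le Cr^2$. Therefore $a^*\le\rho^C\varepsilon^{-1-5\zeta/2}+C\varepsilon^\zeta a^*$, and the last term can be absorbed. The Efron–Stein inequality for the bad coins now gives
$$\mathbb E\operatorname{Var}\big(\mathbb P(A|\mathcal G)\,\big|\,\mathcal G_0\big)\le\sum_{j=1}^k\xi^j\varepsilon^{1+4\zeta}a_{j+1}\le\rho^C\varepsilon^\zeta\to0.$$
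Together with Step 4, this proves (c). ∎

### 5.2. Four arms and gluing for the flat field

We use the following results of Schramm and Smirnov: their compactness theorem, the continuity of crossing events, and the factorization theorem.

**Theorem 5.2** ([SSm]). *Consider a sequence of tile models near a bounded domain, whose tiles have diameter at most $\delta_n\to0$. Suppose that, in all annuli with radii $\delta_n<a<b\le1$, one arm of either colour has probability at most $C(a/b)^c$, and four alternating arms have probability at most $C(a/b)^{1+c}$. Then, along a subsequence:*

*(i) the crossing indicators of any finite family of quads converge jointly in law, and the limiting probability that exactly one of $Q,Q'$ is crossed tends to zero as $Q'\to Q$;*

*(ii) given a domain $D$, a quad $Q\subset D$, a straight line and $\delta>0$, there are finitely many quads in $D$ avoiding the line, and a function of their crossing indicators that equals the crossing indicator of $Q$ with limiting probability at least $1-\delta$.*

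**Proposition 5.3.** *For all $0<a<b$,*
$$\limsup\mathbb P(\mathcal S\in\mathrm{Four}(a,b))\le C(a/b)^{1+\kappa/2}, \tag{5.3}$$
*with $C$ absolute. Along a subsequence, $\mathcal S$ has properties (i) and (ii).*

*Proof.* By (P4) and Proposition 5.1, with probability tending to one the conditional law of $\mathcal S^\sharp$ satisfies RSW bounds for both colours in any fixed finite family of rectangles. This gives polynomial one-arm bounds. By the BK inequality it also gives an exponential tail for the number of black components crossing an annulus. By (b), the same tail bound holds in the limit for $\mathcal S$. Below we may assume that $a<b/100$.

*The bound (5.3).* We count clusters, following van den Berg and Nolin [BN]. Let $Z^*$ be the number of components of $\mathcal S\cap\mathbb A(b/4,b/2)$ crossing this annulus. Let $Z\le Z^*$ be the number of components of $\mathcal S\cap\overline{B(b/2)}$ that cross it. The function
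$$H=-Z\,\mathbf 1\{Z^*\le m\}/m$$
is macroscopic. It is regular at $B_z(a)$ for $z\in B(b/8)$. On $\mathrm{Four}_z(a,b)\cap\{Z^*\le m\}$, filling this square merges two components, so $H_z^+-H_z^-\ge1/m$. Lemma 4.2 and stationarity give
$$\limsup\mathbb P(\mathcal S\in\mathrm{Four}(a,b))\le Cm(a/b)^{1+\kappa}+e^{-cm}.$$
Take $m$ to be a large multiple of $\log(b/a)$.

*The same bound given $\mathcal G$.* For each component $\mathcal C$ of $\mathcal S^\sharp\cap\mathbb A(a,b)$ crossing this annulus, choose a point $x_{\mathcal C}\in\partial B(b/4)$ joined to the inner boundary in $\mathcal C\cap\overline{B(b/4)}$. Make the choice depend only on $\mathcal C$. Given that $\mathcal C$ is a component, the tiles not touching it are unbiased. Sum the one-arm bound over the possible $\mathcal C$, whose expected number is bounded. For small fixed $w>0$ we find that, outside conditional probability $O(w^c)$, no component other than $\mathcal C$ crosses $\mathbb A_{x_{\mathcal C}}(10w^2,w)$ or $\mathbb A_{x_{\mathcal C}}(10w,b/10)$, for any $\mathcal C$.

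Fix a finite family of squares of side $4w^2$ whose central halves cover $\partial B(b/4)$. Let $E$ be the event that, in $\mathcal S\cap\mathbb A(2a,b/2)$, two disjoint squares of the family are both joined to $\partial B(2a)$ but not to each other.

Suppose that $\mathcal S^\sharp$ has two crossing components $\mathcal C,\mathcal C'$ and that the exceptional event does not occur. Then $x_{\mathcal C}$ and $x_{\mathcal C'}$ are at least $10w$ apart. By (b), the squares containing them are joined to $\partial B(2a)$ in $\mathcal S$. A path of $\mathcal S$ between these squares would give a path of $\mathcal S^\sharp$ belonging to both $\mathcal C$ and $\mathcal C'$. So $E$ holds.

The event $E$ is a Boolean combination of connection events, and it implies $\mathrm{Four}(2a,b/5)$. By (c) and (5.3), with probability tending to one,
$$\mathbb P(\mathcal S^\sharp\in\mathrm{Four}(a,b)\mid\mathcal G)\le C(a/b)^{1+\kappa/2}.$$
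The same holds around any fixed centre.

*Gluing.* By a diagonal argument, choose realisations of $\mathcal G$ for which the tile models satisfy the hypotheses of Theorem 5.2, and for which the convergence in (c) holds for all finite families of rational polygonal quads. Pass to the subsequence given by that theorem.

By (b) and the continuity in (i), the crossing indicators of $\mathcal S$ given $\mathcal G$ have the same joint limits as those of $\mathcal S^\sharp$. By (c), so do the unconditioned indicators. This holds first for polygonal quads, and then for all quads by comparison with slightly easier and slightly harder polygonal ones. Properties (i) and (ii) concern only these limits, so they pass to $\mathcal S$. ∎

### 5.3. Proof of Proposition 4.3

We show that, for a large absolute $N$ and a small enough $\eta_0$,
$$\mathbb P\big(f_\alpha\in\mathrm{Four}(2r,Nr/2)\big)\le N^{-1-\kappa/4} \tag{5.4}$$
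whenever $R^\theta\le r\le R$, $\|\alpha\|\le\eta_0$ and $\alpha$ is closed on $\mathbb A(r,Nr)$. This gives the proposition with $\kappa'=\kappa/4$. Indeed, the events (5.4) at the scales $N^ir$ are independent, and the exceptional square affects at most two of them.

If (5.4) fails, it fails along a sequence with $R\to\infty$ and $\delta=\|\alpha\|\to0$. Pass to a subsequence as in Proposition 5.3.

*Straightening the form.* Let $\Gamma$ be the positive horizontal axis, and put $w_0=1+\sqrt\delta\,r$. Choose $t=O(\delta r)$ so that $\alpha_0=tJ_\Gamma^{w_0}$ has the same period as $\alpha$ around the annulus. Then $\alpha-\alpha_0=dv$ on $\mathbb A(r,Nr)$, with $v=o(r)$. Cut off $v$ near the two boundaries and apply Lemma 4.1. The probability in (5.4) is then at most $\mathbb P(f_{\alpha_0}\in\mathrm{Four}(3r,Nr/3))$.

Build $f_{\alpha_0}$ and $f_0$ from the same noise, and rescale so that $r=1$. The two fields coincide outside an $o(1)$-neighbourhood of $\Gamma$. By (4.1), on any fixed rectangle in $\{x_1>0\}$ the first is, in law, a flat field composed with a map tending to the identity. By (i), the approximation in (ii) therefore holds for both fields with the same quads and the same function. Those quads avoid $\Gamma$, so the two fields agree on them. Consequently:

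(∗) *With probability tending to one, a fixed quad in $\{x_1>0\}$ is crossed by both fields or by neither.*

*From quads to paths.* Fix $2\le a<b$ and $0<h<1/10$, and put $V=[a,b]\times[-h,h]$. We claim that the following has probability tending to one. If two points of $\mathbb A(a,b)\setminus V$ are joined in $\mathbb A(a,b)$ by a positive path of one field, then they are joined in $\mathbb A(a-h,b+h)$ by a positive path of the other.

Divide the horizontal sides of $V$ into segments of length $w'$, where $w'\ll w\ll h$. Outside an event of arbitrarily small limiting probability, the following hold.

- Neither $\mathrm{Four}_z(3w,h/4)$ nor $\mathrm{Four}_z(w',w/4)$ occurs at the centre $z$ of any segment. This follows from (5.3) by a union bound, using a $w$-net for the first event, if we choose first $w$ and then $w'$.
- For all segments $\gamma,\gamma'$ at distance at least $w$, the quad $(V;\gamma,\gamma')$ is crossed by both fields or by neither. This is (∗).

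We need only replace those excursions of the path inside $V$ that reach $\{|x_2|\le h/2\}$. Let one of them run from $x\in\gamma$ to $x'\in\gamma'$. Its initial and final parts are paths of diameter at least $h/2$ that are positive for both fields. If $\operatorname{dist}(\gamma,\gamma')<w$, the absence of the first four-arm event joins these two parts. Otherwise the other field crosses $(V;\gamma,\gamma')$, and the absence of the second four-arm event joins this crossing to both parts. In either case $x$ is joined to $x'$, which proves the claim.

*Conclusion.* Suppose that $f_{\alpha_0}\in\mathrm{Four}(3,N/3)$. For small $h$, with high probability no positive path runs a unit distance inside $[3,N]\times[-h,h]$. This follows from (4.1), (P4) and independence. So the two components contain paths in $\mathbb A(4,N/4)$ from points $x^{(1)},x^{(2)}\in\mathbb A(4,5)$ to points of $\mathbb A(N/5,N/4)$, with all four endpoints outside that strip.

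By the claim, $f_0$ has positive paths with the same endpoints in $\mathbb A(4-h,N/4+h)$. If they were joined in $\mathbb A(5,N/5)$, a second application of the claim would join $x^{(1)}$ to $x^{(2)}$ for $f_{\alpha_0}$ in $\mathbb A(3,N/3)$, which is impossible. Hence $f_0\in\mathrm{Four}(5,N/5)$.

By (5.3), the upper limit of the probability in (5.4) is at most $CN^{-1-\kappa/2}$, with $C$ absolute. For large $N$ this is less than $N^{-1-\kappa/4}$, a contradiction. This proves Proposition 4.3, and completes the proofs of Theorems 2.3, 2.2 and 1.1. ∎
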